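\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\MI}{{\operatorname{MI}}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\intr}[1]{\operatorname{int}(#1)}
\newcommand{\setcond}[2]{\left\{#1 \, : \, #2 \right\}}
\newcommand{\sprod}[2]{\langle #1 , #2 \rangle}

\newtheoremstyle{scthm}{\topsep}{\topsep}{\itshape}{}{\scshape}{.}{.5em}{}
\newtheoremstyle{screm}{\topsep}{\topsep}{}{}{\scshape}{.}{.5em}{}
\theoremstyle{scthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
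\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{screm}
\newtheorem{remark}[theorem]{Remark}

\title{\textsc{Rates of convergence for lattice-free cutting planes:\\ the split rank is polynomial}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cutting planes for mixed-integer linear programs are derived from lattice-free sets, the simplest of which are the splits. Finitely many rounds of split cuts produce the integer hull of a rational polyhedron. In the presence of continuous variables, the mixed-integer hull is produced by finitely many rounds of cuts from $\Z^d$-maximal integral lattice-free polyhedra (Del Pia and Weismantel, 2012). In neither case does a polynomial bound on the number of rounds seem to have been known, even for three integer variables.

We prove such bounds in all dimensions. If $A$ is an integral matrix with $d$ columns and subdeterminants at most $\Delta$ in absolute value, then the split rank of the polyhedron given by $Ax \le b$ is $O(d^4 \log (2d\Delta))$. The dependence on $\Delta$ is optimal for $d \ge 3$. With $d$ integer variables and any number of continuous ones, the iterated split closures converge geometrically, at a rate that depends only on $d$. Polynomially many rounds of split cuts, followed by $d-1$ rounds of cuts from $\Z^d$-maximal polyhedra, give the mixed-integer hull exactly.
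Our method also yields a cutting-plane algorithm that solves bounded integer programs in every fixed dimension in polynomial time, using split cuts and no branching.
\end{abstract}

\noindent\emph{2010 Mathematics Subject Classification:} 52B20, 52C07, 90C10, 90C11

\medskip
\noindent\emph{Keywords:} cutting planes; lattice-free sets; mixed-integer optimization; self-concordant barrier; split rank

\section{Introduction}

A convex set $L \subseteq \R^d$ with nonempty interior is \emph{lattice-free} if $\intr{L} \cap \Z^d = \emptyset$. The basic examples are the \emph{splits} $\setcond{x \in \R^d}{\pi_0 \le \sprod{\pi}{x} \le \pi_0 + 1}$, where $\pi \in \Z^d$ is primitive and $\pi_0 \in \Z$. We write $\cS$ for the family of all splits.

Let $K \subseteq \R^{d+n}$ be convex. An affine inequality is an \emph{$L$-cut} for $K$ if it holds on $K \setminus (\intr{L} \times \R^n)$. For a family $\cL$ of lattice-free sets, the \emph{$\cL$-closure} $c_\cL(K)$ consists of the points of $K$ that satisfy all $L$-cuts with $L \in \cL$. Its $k$-fold iterate is denoted by $c_\cL^k(K)$. All iterates contain the \emph{mixed-integer hull} $K_\MI := \conv(K \cap (\Z^d \times \R^n))$, and the least $k$ with $c_\cL^k(K) = K_\MI$ is the \emph{$\cL$-rank} of $K$. For $\cL = \cS$ one speaks of split cuts and of the \emph{split rank}.

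In the pure integer case $n=0$, every rational polyhedron has finite split rank, because the Chv\'atal--Gomory cuts are split cuts; see \cite[\S 23]{Sch}. The Chv\'atal rank, however, can be exponential in the encoding length already in the plane \cite[\S 23.3]{Sch}. This leads to the following question: do the additional cuts remove this defect, so that the split rank is bounded by a polynomial in the encoding length? We show that they do.

\begin{theorem}\label{thm:pure}
Let $A \in \Z^{m \times d}$ and $b \in \Z^m$, and let $\Delta \ge 1$ bound the absolute values of all subdeterminants of $A$. Then the split rank of $\setcond{x \in \R^d}{Ax \le b}$ is $O(d^4 \log (2d\Delta))$.
\end{theorem}

The implied constant is absolute. In particular, the bound is polynomial in the encoding length of $A$, also when $d$ varies, and it does not depend on $b$ or $m$.

To our knowledge, the best general bound so far was the one for the Chv\'atal rank due to Cook, Gerards, Schrijver and Tardos \cite{CGST}. It is exponential in $d$ and grows like a power of $\Delta$. Bounds that depend only on $d$ are available for polytopes in $[0,1]^d$ \cite{Bal}, for polyhedra without integer points \cite{CCT}, and for $d = 2$; see \cite{CDDF,BCDJ}. No such bound exists for $d=3$ \cite{CDDF}. The example that shows this also shows that the term $\log \Delta$ in Theorem~\ref{thm:pure} is best possible; see Proposition~\ref{prop:lower}.

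For $n > 0$ the situation is different, as the split rank can be infinite \cite{CKS}. The sets $c_\cS^k(P)$ still converge to $P_\MI$. This was proved for polytopes by Owen and Mehrotra \cite{OM} and for rational polyhedra $P$ by Del Pia and Weismantel \cite{DW}; see also \cite{Ave}. In \cite{DW} it is further shown that the convergence becomes finite if one uses all \emph{integral} lattice-free polyhedra, that is, those which are the convex hull of their integer points. It suffices to use the family $\cM$ of the inclusion-maximal ones, which are called \emph{$\Z^d$-maximal}. No proper subfamily of $\cM$ is enough \cite{Del}, and $\cM$ is finite up to unimodular equivalence \cite{AWW,NZ}. These facts motivated the classification of $\cM$ for $d=3$ by Averkov, Kr\"umpelmann and Weltge \cite{AKW}. They leave open how many rounds are needed, and how often the complicated members of $\cM$ have to be used. Our second result addresses both points.

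\begin{theorem}\label{thm:mixed}
There is a polynomial $q$ such that, for all $d \ge 1$ and $n \ge 0$ and every rational polyhedron $P \subseteq \R^{d+n}$ given by a system of encoding length $\sigma$, one has
\[
c_\cM^{\,d-1}\big(c_\cS^k(P)\big) = P_\MI \qquad \text{for all } k \ge q(\sigma).
\]
\end{theorem}

Since $\cS \subseteq \cM$, we obtain an effective form of the theorem of Del Pia and Weismantel.

\begin{corollary}
The $\cM$-rank of a rational polyhedron is bounded by a polynomial in its encoding length.
\end{corollary}

For instance, with three integer variables, the polyhedra of \cite{AKW} other than the split are needed in the last two rounds only. On the way to Theorem~\ref{thm:mixed} we show that each round of split cuts improves the bound on the violation of a valid inequality by the factor $\exp(-1/(500 d^3))$, whatever the number of continuous variables is; see Proposition~\ref{prop:rate}.

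A single round may consist of very many cuts, so a bound on the rank does not by itself give an efficient procedure. Integer programs of fixed dimension are solvable in polynomial time by the branching algorithm of Lenstra \cite{Len} and its successors \cite{RR,DSE}. For $d=2$, Basu, Conforti, Di Summa and Jiang \cite{BCDJ} achieved polynomial time with split cuts. We do so in every fixed dimension.

\begin{theorem}\label{thm:algorithm}
For each fixed $d$, there is a polynomial-time algorithm that, given a rational polytope $P \subseteq \R^d$ and $c \in \Z^d$, computes polytopes $P = R_0 \supseteq R_1 \supseteq \ldots \supseteq R_N$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $R_{j+1}$ arises from $R_j$ by adding one split cut for $R_j$, which cuts off a vertex of $R_j$.
\item Either $R_N = \emptyset$, or the algorithm returns an integer point maximizing $\sprod{c}{x}$ over $R_N$.
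\end{enumerate}
\end{theorem}

The algorithm uses only vertex enumeration, basis reduction and rounding. It never divides the problem into subproblems.

\subsection*{Proof strategy}

Suppose that we want to derive an inequality $h \le 0$. We enclose the part of $K$ where $h>0$ in $\Omega \times \R^n$, where $\Omega$ is an open convex set without integer points. The maximum of $h$ is a poor measure of progress, since one round of split cuts can be arbitrarily weak \cite{BBCM}. Instead, we follow the maximum of $h/G$, where $G$ is a positive concave function on $\Omega$ obtained from a self-concordant barrier. This ratio is modelled on the potential function of Karmarkar \cite{Kar}.

The barrier assigns to each $x \in \Omega$ an ellipsoid that is centered at $x$ and contained in $\Omega$. By a transference theorem of Banaszczyk \cite{Ban}, this ellipsoid lies in a split after being shrunk by the factor $5d$. On the boundary of the shrunken ellipsoid, $G$ stays below its tangent at $x$ by a definite factor. Hence the tangent can be lowered by this factor, and the result is a split cut. It follows that the maximum of $h/G$ decreases geometrically. This argument is given in Section~\ref{sec:rate} and applies to arbitrary convex sets $K$.

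In Sections~\ref{sec:pure} and \ref{sec:mixed} we construct suitable sets $\Omega$ for rational polyhedra. In the pure integer case, a final rounding step proves Theorem~\ref{thm:pure}. In the mixed-integer case, the remaining error is removed by an induction over the faces of $P_\MI$. The idea of this induction is from \cite{DW}. We arrange it so that all split rounds come first and all encoding lengths stay polynomial.

Section~\ref{sec:algorithm} contains the algorithm. Each of its tangent cuts removes a whole cell of a subdivision of the kind introduced by Hayes and Larman \cite{HL}, and there are only polynomially many cells.

\subsection*{Basic notation and terminology}

We refer to \cite{Sch,CCZ} for polyhedra, encoding lengths and integer programming, and to \cite{NN,Nes} for barriers. Points of $\R^{d+n}$ are written as $p = (x,y)$ and $p' = (x',y')$ with $x,x' \in \R^d$. We call $p$ a \emph{mixed-integer point} if $x \in \Z^d$. Functions on $\R^d$ are also regarded as functions on $\R^{d+n}$. An affine function is \emph{integral} if all its coefficients, including the constant term, are integers. The dual of a norm $\|\cdot\|$ is denoted by $\|\cdot\|_*$. The symbol $\poly(\sigma)$ stands for a quantity bounded by a polynomial in $\sigma$ that depends on no other data.

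Two simple facts will be used without further mention. First, $K \subseteq K'$ implies $c_\cL(K) \subseteq c_\cL(K')$. Second, if $f$ is a nonconstant integral affine function on $\R^d$, then the set $\setcond{x}{0 < f(x) < 1}$ is contained in the interior of a split.

\section{Approximation of lattice-free cuts by split cuts}\label{sec:rate}

In this section we prove the convergence estimate on which all other results rest.

\subsection*{Barriers and their ellipsoids}

Let $\Omega \varsubsetneq \R^d$ be nonempty, open and convex, and let $\nu \ge 1$. A \emph{$\nu$-barrier} for $\Omega$ is a convex $C^3$-function $\Phi \colon \Omega \to \R$ that tends to $+\infty$ at every boundary point of $\Omega$ and satisfies
\[
|D^3\Phi(x)[u,u,u]| \le 2 \|u\|_x^3, \qquad |D\Phi(x)[u]| \le \sqrt{\nu}\, \|u\|_x
\]
for all $x \in \Omega$ and $u \in \R^d$. Here $\|u\|_x := (D^2\Phi(x)[u,u])^{1/2}$, which is in general a seminorm. We need the following known facts.

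\begin{enumerate}[label=(B\arabic*)]
\item\label{b:dikin} If $\|u\|_x < 1$, then $x + u \in \Omega$ and $\|u\|_{x+tu} \ge \|u\|_x/(1 + t\|u\|_x)$ for $0 \le t \le 1$; see \cite[Theorem~4.1.5]{Nes}.
\item\label{b:universal} Every $\Omega$ has a $d$-barrier. Nesterov and Nemirovskii \cite{NN} proved this with $O(d)$ in place of $d$, and the value $d$ is due to Lee and Yue \cite{LY}. (If $\Omega$ contains lines, one pulls back a barrier from the quotient by its lineality space.)
\item\label{b:log} If $\Omega$ is given by $\nu$ strict affine inequalities $\ell_i > 0$, then $-\sum_i \log \ell_i$ is a $\nu$-barrier for $\Omega$.
\end{enumerate}

Given a $\nu$-barrier $\Phi$, we put
\[
G(x) := \exp\Big(-\frac{\Phi(x)}{2\nu}\Big), \qquad T_x(x') := G(x) + DG(x)[x'-x].
\]
Thus $T_x$ is the affine function on $\R^d$ that is tangent to $G$ at $x$. We also fix numbers
\begin{equation}\label{eq:kappa}
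0 < \theta \le \frac15, \qquad \kappa := \frac{\theta^2}{20 \nu}.
\end{equation}

\begin{lemma}\label{lem:gap}
The function $G$ is concave on $\Omega$. If $x \in \Omega$ and $\|u\|_x = \theta$, then
\[
G(x+u) \le (1-\kappa)\, T_x(x+u).
\]
\end{lemma}

\begin{proof}
For $x \in \Omega$ and $u \in \R^d$, let $g(t) := G(x+tu)$. Wherever $g$ is defined, we have
\begin{equation}\label{eq:second}
g''(t) = g(t) \left( \frac{(D\Phi(x+tu)[u])^2}{4\nu^2} - \frac{\|u\|_{x+tu}^2}{2\nu} \right) \le - g(t)\, \frac{\|u\|_{x+tu}^2}{4\nu}.
\end{equation}
Hence $G$ is concave.

Now let $\|u\|_x = \theta$. By \ref{b:dikin}, the function $g$ is defined on $[0,1/\theta)$. It is positive and concave there, so $g(t) \ge (1-\theta) g(0)$ for $0 \le t \le 1$. For these $t$, \ref{b:dikin} and \eqref{eq:second} give
\[
g''(t) \le - g(0)\, \frac{(1-\theta)\theta^2}{4\nu(1+\theta)^2} \le - g(0)\, \frac{\theta^2}{8\nu}.
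\]
Taylor's formula yields $g(1) \le T_x(x+u) - g(0)\theta^2/(16\nu)$. Moreover, $|g'(0)| \le g(0)\theta/(2\sqrt{\nu})$, and so $T_x(x+u) \le \frac{11}{10} g(0)$. Therefore $\kappa\, T_x(x+u) \le g(0)\theta^2/(16\nu)$, and the assertion follows.
\end{proof}

The next lemma produces the cuts. It does not assume that $\Omega$ is lattice-free.

\begin{lemma}[Tangent cuts]\label{lem:cut}
Let $K \subseteq \R^{d+n}$ be convex and let $h$ be an affine function with $h \le G$ on $K \cap (\Omega \times \R^n)$. Let $p = (x,y) \in K$ satisfy $x \in \Omega$ and $h(p) > (1-\kappa) G(x)$. Assume that $S$ is a split with
\begin{equation}\label{eq:insplit}
\setcond{x + u}{\|u\|_x < \theta} \subseteq \intr{S}.
\end{equation}
Then $h \le (1-\kappa) T_x$ is an $S$-cut for $K$, and $p$ violates it.
\end{lemma}

\begin{proof}
Let $V$ be the set of points of $K$ that violate the inequality. It is convex and contains $p$. If $p' \in K$ satisfies $\|x'-x\|_x = \theta$, then $x' \in \Omega$, and Lemma~\ref{lem:gap} gives
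\[
h(p') \le G(x') \le (1-\kappa) T_x(x').
\]
Thus no such $p'$ belongs to $V$. By convexity, all $p' \in V$ satisfy $\|x'-x\|_x < \theta$. In view of \eqref{eq:insplit}, we obtain $V \subseteq \intr{S} \times \R^n$.
\end{proof}

\subsection*{The effect of repeated rounds}

If $\Omega$ has no integer points, then a split as in \eqref{eq:insplit} exists for $\theta = 1/(5d)$. This is a consequence of the following theorem of Banaszczyk \cite{Ban}: for every Euclidean norm $\|\cdot\|$ on $\R^d$ and every $x \in \R^d \setminus \Z^d$, there is a nonzero $\pi \in \Z^d$ with
\begin{equation}\label{eq:ban}
\dist(\sprod{\pi}{x}, \Z) \ge \frac{\|\pi\|_*}{5d} \, \min_{z \in \Z^d} \|z - x\|.
\end{equation}

\begin{lemma}\label{lem:transference}
Let $\|\cdot\|$ be the seminorm of a positive semidefinite quadratic form on $\R^d$, and let $x \in \R^d$ satisfy $\|z - x\| \ge 1$ for all $z \in \Z^d$. Then $\setcond{x+u}{\|u\| < 1/(5d)}$ is contained in the interior of a split.
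\end{lemma}

\begin{proof}
For $0 < \eta \le 1$, apply \eqref{eq:ban} to the norm $(\|u\|^2 + \eta \sprod{u}{u})^{1/2}$. We get a nonzero $\pi \in \Z^d$ with
\[
|\sprod{\pi}{u}| \le 5d \, \dist(\sprod{\pi}{x},\Z) \, \big(\|u\|^2 + \eta \sprod{u}{u}\big)^{1/2} \qquad \text{for all } u \in \R^d.
\]
The distance is at most $1/2$, so $\pi$ lies in a bounded set that does not depend on $\eta$. Hence a single $\pi$ works for a sequence $\eta \to 0$, and thus for $\eta = 0$. Since $\pi$ is nonzero, the distance is positive. For $\|u\| < 1/(5d)$, the number $\sprod{\pi}{x+u}$ therefore lies strictly between the same two consecutive integers as $\sprod{\pi}{x}$.
\end{proof}

\begin{theorem}[Geometric convergence]\label{thm:rate}
Let $\Omega \subseteq \R^d$ be open and convex with $\Omega \cap \Z^d = \emptyset$. Let $K \subseteq \R^{d+n}$ be convex, let $h$ be an affine function with $h \le 1$ on $K$, and let $0 < \varepsilon \le 1$. Assume that
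\begin{equation}\label{eq:margin}
x + \varepsilon\, h(p)\, (x - x') \in \Omega \qquad \text{for all } p, p' \in K \text{ with } h(p) > 0 \text{ and } h(p') > 0.
\end{equation}
Then, for every $k \ge 0$,
\[
h \le \frac{2}{\varepsilon} \exp\Big(-\frac{k}{500\, d^3}\Big) \qquad \text{on } c_\cS^k(K).
\]
\end{theorem}

\begin{proof}
Fix $p' \in c_\cS^k(K)$ with $h(p') > 0$. Taking $p = p'$ in \eqref{eq:margin} shows that $x' \in \Omega$. By \ref{b:universal}, we can choose a $d$-barrier for $\Omega$. Let $\theta := 1/(5d)$, so that $\kappa = 1/(500 d^3)$. We show by induction on $j$ that
\begin{equation}\label{eq:induction}
h_j := \frac{\varepsilon\, G(x')}{2 (1-\kappa)^j}\, h \le G \qquad \text{on } c_\cS^j(K) \cap (\Omega \times \R^n).
\end{equation}

For $j = 0$, it suffices to consider points $p \in K$ with $h(p) > 0$. By \eqref{eq:margin}, $x$ is a convex combination of $x'$ and a point of $\Omega$, in which $x'$ has the weight $\varepsilon h(p)/(1 + \varepsilon h(p)) \ge \varepsilon h(p)/2$. As $G$ is concave and positive, we get $G(x) \ge \varepsilon h(p) G(x')/2$.

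Assume \eqref{eq:induction} for some $j$, and let $p \in c_\cS^j(K)$ satisfy $x \in \Omega$ and $h_{j+1}(p) > G(x)$. The latter means $h_j(p) > (1-\kappa) G(x)$. By \ref{b:dikin}, every $z \in \Z^d$ has $\|z - x\|_x \ge 1$. So Lemma~\ref{lem:transference} provides a split satisfying \eqref{eq:insplit}. Lemma~\ref{lem:cut}, applied to $c_\cS^j(K)$ and $h_j$, shows that $p \notin c_\cS^{j+1}(K)$. This proves \eqref{eq:induction} for $j+1$.

Evaluating \eqref{eq:induction} for $j = k$ at $p'$ gives $h(p') \le 2(1-\kappa)^k/\varepsilon$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:rate} applies directly to intersection cuts. Let $L$ be closed and lattice-free, let $f \in \intr{L}$, let $\psi$ be the gauge function of $L - f$, and assume $f - L \subseteq \alpha (L - f)$. Consider the cone $K$ given by $x = f + \sum_j y_j r_j$ and $y \ge 0$, and let $h := 1 - \sum_j \psi(r_j) y_j$. If $w$ denotes the point in \eqref{eq:margin}, then $\psi(w - f) \le 1 - h(p) + \varepsilon h(p)(1+\alpha)$. Thus \eqref{eq:margin} holds for $\Omega = \intr{L}$ and $\varepsilon = 1/(2+2\alpha)$. Consequently, $O(d^3 \log(2+\alpha))$ rounds of split cuts yield $\sum_j \psi(r_j) y_j \ge 1/2$. In contrast, a single round does not approximate all intersection cuts within a constant factor \cite{BBCM}.
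\end{remark}

\section{The pure integer case}\label{sec:pure}

To apply Theorem~\ref{thm:rate} to a polyhedron, we obtain $\Omega$ by relaxing its inequalities slightly. We begin with two observations that will also be used for $n > 0$.

\subsection*{Relaxing the inequalities}

\begin{lemma}\label{lem:drop}
Let $P \subseteq \R^{d+n}$ be given by finitely many rational affine inequalities $s_i \ge 0$. Let $g$ be a rational affine function with $g \le 0$ on $P_\MI$ such that $C := \setcond{p \in P}{g(p) \ge 0}$ is nonempty. Let $I$ be the set of those $i$ for which $s_i$ is bounded on $C$. Then $g(p) \le 0$ for every mixed-integer point $p$ that satisfies $s_i(p) \ge 0$ for all $i \in I$.
\end{lemma}

\begin{proof}
For each $i \notin I$, the polyhedron $C$ has an integral recession direction along which $s_i$ increases strictly. Let $r$ be the sum of these directions. Neither $g$ nor any $s_i$ decreases along $r$. So, for $p$ as in the statement and a large $j \in \N$, the point $p + jr$ is a mixed-integer point of $P$, and $g(p) \le g(p+jr) \le 0$.
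\end{proof}

In the situation of Lemma~\ref{lem:drop}, assume that $t := \max_P g$ is finite and positive, and put $h := g/t$. Let $B \ge 1$ be an upper bound on $C$ for all $s_i$ with $i \in I$. Let $0 < \varepsilon \le 1/2$, and let $p,p' \in P$ satisfy $h(p), h(p') > 0$. Then the point $w := p + \varepsilon h(p)(p - p')$ satisfies
\begin{equation}\label{eq:w}
\tfrac12 h(p) \le h(w) \le \tfrac32 h(p) \qquad \text{and} \qquad s_i(w) \ge - \varepsilon B\, h(p) \quad \text{for } i \in I.
\end{equation}
Indeed, $h(w) = h(p)\big(1 + \varepsilon(h(p) - h(p'))\big)$ and $s_i(w) = (1 + \varepsilon h(p)) s_i(p) - \varepsilon h(p) s_i(p')$.

\subsection*{The upper bound}

Let $A$, $b$ and $\Delta$ be as in Theorem~\ref{thm:pure}, and let $P := \setcond{x \in \R^d}{Ax \le b}$. We use two results from \cite{CGST}; see also \cite[Theorems~17.2 and 17.4]{Sch}.

\begin{enumerate}[label=(P\arabic*)]
\item\label{p:prox} If $x^*$ maximizes a linear function over $P$ and $P \cap \Z^d \ne \emptyset$, then the maximum over $P \cap \Z^d$ is attained at a point $z$ with $\|z - x^*\|_\infty \le d\Delta$.
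\item\label{p:normals} The integer hull $P_\MI$ can be described by inequalities whose normal vectors are integral and have entries at most $d^{2d}\Delta^d$ in absolute value.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
We may assume $P \ne \emptyset$. If $P$ has integer points, let $c$ be one of the normal vectors in \ref{p:normals} and let $\delta \in \Z$ be the maximum of $\sprod{c}{x}$ over $P \cap \Z^d$. Otherwise, let $c$ be the zero vector and $\delta := -1$. Put $g(x) := \sprod{c}{x} - \delta$. It suffices to show that $g \le 0$ holds on $c_\cS^k(P)$ for some $k = O(d^4 \log(2d\Delta))$.

The function $g$ is bounded from above on $P$, since a nonempty integer hull has the same recession cone as $P$. Let $x^*$ maximize $g$ over $P$ and let $t := g(x^*)$. We may assume $t > 0$. In the first case, \ref{p:prox} gives $t \le d\Delta \|c\|_1$, and in the second case $t = 1$. Hence $t \le (2d\Delta)^{O(d)}$.

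\emph{Step 1: Removing distant inequalities.}
Write the system $Ax \le b$ as $s_i \ge 0$ with $s_i(x) := b_i - \sprod{a_i}{x}$. Let $P'$ be defined by those inequalities for which $s_i(x^*) \le d^2\Delta^2$. They include all inequalities that are tight at $x^*$, so $x^*$ maximizes $g$ over $P'$. If $P'$ has integer points, then by \ref{p:prox} the maximum of $g$ over them is attained at some $z$ with $\|z - x^*\|_\infty \le d\Delta$. As $\|a_i\|_1 \le d\Delta$, the point $z$ satisfies the removed inequalities. Thus $z \in P$ and $g(z) \le 0$. We conclude that $g \le 0$ on $P'_\MI$.

\emph{Step 2: Bounding the slacks.}
Define $C$ and $I$ as in Lemma~\ref{lem:drop} for $P'$ and $g$. After an integral translation, we have $x^* \in [0,1]^d$. Then the inequalities of $P'$ have integer coefficients and right-hand sides of absolute value at most $2d^2\Delta^2$. The coefficients of $g$ are integers of absolute value at most $(2d\Delta)^{O(d)}$. By Cramer's rule, every minimal face of $C$ contains a point with coordinates bounded by $(2d\Delta)^{O(d)}$. For $i \in I$, the maximum of $s_i$ over $C$ is attained on a minimal face. So \eqref{eq:w} holds for $P'$ with some $B \le (2d\Delta)^{O(d)}$.

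\emph{Step 3: Applying the convergence estimate.}
Let
\[
\Omega := \setcond{x \in \R^d}{g(x) > 0 \text{ and } s_i(x) > -1 \text{ for all } i \in I}.
\]
The functions $s_i$ are integral, so Lemma~\ref{lem:drop} shows that $\Omega \cap \Z^d = \emptyset$. By \eqref{eq:w}, condition \eqref{eq:margin} holds for $K = P'$, $h = g/t$ and $\varepsilon = 1/(2B)$. Theorem~\ref{thm:rate} yields
\[
g \le 4Bt \exp\big(-k/(500 d^3)\big) \qquad \text{on } c_\cS^k(P').
\]
Thus $g < 1$ on $c_\cS^k(P)$ for some $k = O(d^4 \log(2d\Delta))$. If $g$ is the constant $1$, this means that $c_\cS^k(P)$ is empty. Otherwise $g$ is integral, and the points of $c_\cS^k(P)$ with $g > 0$ lie in the interior of a split. Hence $g \le 0$ on $c_\cS^{k+1}(P)$.
\end{proof}

\subsection*{A lower bound}

The following polytopes go back to \cite{CKS} and were used for pure integer problems in \cite{CDDF}. We include the short proof to record the rate. For $t > 0$, let
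\[
P(t) := \conv\big((0,0,0),\, (2,0,0),\, (0,2,0),\, (\tfrac23,\tfrac23,t)\big).
\]

\begin{proposition}\label{prop:lower}
One has $P(t/2) \subseteq c_\cS(P(t))$ for $(d,n) = (2,1)$ and $t > 0$, and also for $(d,n) = (3,0)$ and $t \ge 2$.
\end{proposition}

\begin{proof}
Let $q := (\frac23,\frac23)$ and consider a split $\{0 \le f \le 1\}$, where $f$ is integral. The base of $P(t)$ has integral vertices. So it suffices to write $(q,t/2)$ as a convex combination of points of $P(t)$ with $f \notin (0,1)$. We may assume $0 < f(q,t/2) < 1$.

If $f$ depends on the third coordinate, then $t \ge 2$, and the points $(q, t/2 \pm 1)$ will do. Otherwise, replacing $f$ by $1-f$ if necessary, we have $f(q) = 1/3$. The values of $f$ at the three vertices of the base are integers of equal parity with sum $1$. Hence $f(v) \le -1$ at one of these vertices $(v,0)$, and $f \le 0$ at $p := \frac34 (q,t) + \frac14 (v,0)$. The midpoint $(w,0)$ of the opposite edge of the base is integral, and $(q,t/2) = \frac23 p + \frac13 (w,0)$.
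\end{proof}

In both settings, the mixed-integer hull of $P(t)$ is its base. For $t = 2^j$, the polytope $P(t)$ is described by an integral system with $\Delta = O(t^2)$, and its split rank for $d=3$ exceeds $j$. The same holds for its product with $\R^{d-3}$ when $d>3$: a split that involves one of the additional variables yields no cut. Thus the dependence on $\Delta$ in Theorem~\ref{thm:pure} is optimal for every fixed $d \ge 3$. The case $(d,n) = (2,1)$ shows that the convergence in Theorem~\ref{thm:rate} is in general not faster than geometric.

\section{The mixed-integer case}\label{sec:mixed}

Throughout this section, $P \subseteq \R^{d+n}$ is given by integral affine inequalities $s_i \ge 0$. The encoding length of this system is $\sigma \ge d+n$. Clearing denominators in a rational system increases its encoding length only polynomially.

\subsection*{The rate of convergence of the split closures}

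\begin{proposition}\label{prop:rate}
Let $g$ be an integral affine function of encoding length $\tau$ that is bounded from above on $P$ and satisfies $g \le 0$ on $P_\MI$. Then, for every $k \ge 0$,
\[
g \le 2^{\poly(\sigma + \tau)} \exp\Big(-\frac{k}{500\, d^3}\Big) \qquad \text{on } c_\cS^k(P).
\]
\end{proposition}

\begin{proof}
We may assume that $P \ne \emptyset$ and $t := \max_P g > 0$. Let $h := g/t$, and let $I$ and $B$ be as in \eqref{eq:w}. Since $t$ and the maxima defining $B$ are optimal values of linear programs, we can take $t, 1/t, B \le 2^{\poly(\sigma+\tau)}$.

Fix $z \in \Z^d$ and consider the system $s_i(z,y) \ge 0$, $i \in I$, in the variables $y$. If it is infeasible, Farkas' lemma provides integers $\lambda_i \ge 0$ such that $\sum_{i \in I} \lambda_i s_i(z,y)$ is independent of $y$ and negative. By integrality,
\begin{equation}\label{eq:farkas}
1 \le - \sum_{i \in I} \lambda_i s_i(z,y) \qquad \text{for all } y \in \R^n.
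\end{equation}
If the system is feasible, then $g(z,y) \le 0$ for all its solutions by Lemma~\ref{lem:drop}. In this case, linear programming duality provides numbers $\lambda_i \ge 0$ with
\begin{equation}\label{eq:dual}
g(z,y) \le - \sum_{i \in I} \lambda_i s_i(z,y) \qquad \text{for all } y \in \R^n.
\end{equation}
The multipliers can be chosen on an extreme ray, respectively at a vertex, of a polyhedron that is defined by the coefficients of $y$ in $g$ and the $s_i$. Therefore $\sum_i \lambda_i \le D$ for some $1 \le D \le 2^{\poly(\sigma+\tau)}$ that does not depend on $z$.

Put $\eta := \min\{1,t\}/(2D)$, and let $\Omega$ be the projection onto $\R^d$ of the open convex set
\[
W := \setcond{p \in \R^{d+n}}{0 < h(p) < 2 \text{ and } s_i(p) > -\eta\, h(p) \text{ for all } i \in I}.
\]
Suppose that $p = (z,y) \in W$ with $z \in \Z^d$. Then $-\sum_i \lambda_i s_i(p) \le D\eta\, h(p)$. This number is smaller than both $1$ and $g(p) = t\,h(p)$, which contradicts \eqref{eq:farkas} or \eqref{eq:dual}. Hence $\Omega \cap \Z^d = \emptyset$.

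Let $\varepsilon := \eta/(4B)$. By \eqref{eq:w}, the point $w$ considered there has $0 < h(w) < 2$ and $s_i(w) \ge -2\varepsilon B\, h(w) > -\eta\, h(w)$ for $i \in I$. So $w \in W$, and \eqref{eq:margin} holds. Theorem~\ref{thm:rate} now gives the assertion, because $2t/\varepsilon \le 2^{\poly(\sigma+\tau)}$.
\end{proof}

\subsection*{Reaching the mixed-integer hull}

Assume that $Q := P_\MI$ is nonempty. By Meyer's theorem, $Q$ is a rational polyhedron with the same recession cone as $P$. It is generated by finitely many mixed-integer points and integral rays, each of encoding length $\poly(\sigma)$; see \cite[\S 4.8]{CCZ}. Consequently, $Q$ is described by integral inequalities $g \le 0$, each of encoding length $\poly(\sigma)$; see \cite[Theorem~10.2]{Sch}. We choose them so that each is tight somewhere on $Q$.

Call an integral affine function $g$ \emph{supporting} if $\max_Q g = 0$. For such $g$, let $F(g) \subseteq \R^d$ be the projection of the face $\setcond{p \in Q}{g(p) = 0}$. This is an integral polyhedron, generated by the projections of some generators of $Q$. Hence its affine hull and each of its facets can be described with encoding length $\poly(\sigma)$, however large the coefficients of $g$ are.

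\begin{lemma}\label{lem:tilt}
Let $g$ be supporting, and let $f$ be an integral affine function on $\R^d$ of encoding length at most $\tau$ with $\max_{F(g)} f = 0$. There is a positive integer $M \le 2^{\poly(\sigma+\tau)}$, depending only on $\sigma$ and $\tau$, such that $Mg + f$ is supporting and
\[
F(Mg+f) = \setcond{x \in F(g)}{f(x) = 0}.
\]
\end{lemma}

\begin{proof}
We evaluate $g$ and $f$ at the generators of $Q$, using the linear parts in the case of a ray. Where $g$ vanishes, we have $f \le 0$. At every other generator, $g \le -2^{-\poly(\sigma)}$ by integrality, while $|f| \le 2^{\poly(\sigma+\tau)}$. So we can choose $M$ with $\frac{M}{2} g + f \le 0$ on $Q$. Then $Mg + f \le \frac{M}{2} g \le 0$ on $Q$, and $Mg+f$ vanishes exactly at the points of $Q$ with $g = f = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
If $P_\MI = \emptyset$, apply Proposition~\ref{prop:rate} to the constant function $g = 1$. It shows that $c_\cS^k(P) = \emptyset$ for some $k = \poly(\sigma)$. So let $Q = P_\MI$ be nonempty. To each supporting function $g$ we attach further functions, distinguishing two cases.

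\emph{Case 1: The relative interior of $F(g)$ contains no integer point.}
Let $j := \dim F(g)$, so that $j \ge 1$. The Hermite normal form provides a unimodular change of coordinates of encoding length $\poly(\sigma)$ after which $F(g) = F' \times \{0\}^{d-j}$. Let $L(g)$ be the polyhedron given by $F' \times \R^{d-j}$ in these coordinates. It is integral and lattice-free, and it is a split if $j = 1$. Describe its facets by integral inequalities $f \le 0$ of encoding length $\poly(\sigma)$, with a bound independent of $g$. We call the functions $Mg + f$ from Lemma~\ref{lem:tilt} the \emph{successors} of $g$. Each successor $g'$ is supporting and has $\dim F(g') = j-1$.

If $g(p) > 0$ and $g'(p) \le 0$ for all successors $g'$, then $f(x) < 0$ for all the functions $f$, that is, $x \in \intr{L(g)}$. Thus $g \le 0$ is an $L(g)$-cut for every convex set on which all successors of $g$ are nonpositive.

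\emph{Case 2: The relative interior of $F(g)$ contains an integer point $z$.}
We claim that $g(p) \le 0$ for all $p \in P$ with $x \in \aff F(g)$. Indeed, $z$ is a convex combination of $x$ and a point $x' \in F(g)$ in which $x$ has positive weight. Choose $p' = (x',y') \in Q$ with $g(p') = 0$. The corresponding combination of $p$ and $p'$ is a mixed-integer point of $P$, so $g$ is nonpositive there. This proves the claim.

By linear programming duality, there are a positive integer $D$ and an integral affine function $f$ on $\R^d$ that vanishes on $F(g)$ such that
\[
D g \le f \qquad \text{on } P.
\]
The encoding lengths of $D$ and $f$ are polynomial in $\sigma$ and the encoding length of $g$. We call the supporting function $\widehat{g} := Mg + f$ from Lemma~\ref{lem:tilt} the \emph{companion} of $g$.

If $p \in P$ satisfies $g(p) > 0$ and $\widehat{g}(p) < 1$, then $0 < f(x) < 1$. In particular, $f$ is nonconstant if such a $p$ exists. Thus $g \le 0$ is a split cut for every convex subset of $P$ on which $\widehat{g} < 1$.

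\medskip
Let $\Gamma$ consist of the functions in the chosen description of $Q$ and all their iterated successors. A chain of successors has at most $d$ steps. Each step multiplies by an integer $M \le 2^{\poly(\sigma)}$ and adds a function of encoding length $\poly(\sigma)$, with bounds that do not depend on the step. So all members of $\Gamma$, and all their companions, have encoding length $\poly(\sigma)$. They are bounded from above on $P$, since $P$ and $Q$ have the same recession cone. By Proposition~\ref{prop:rate}, there is $k_0 = \poly(\sigma)$ such that all companions are smaller than $1$ on $R_0 := c_\cS^{k_0}(P)$. Put
\[
R_1 := c_\cS(R_0), \qquad R_2 := c_\cS(R_1), \qquad R_{j+1} := c_\cM(R_j) \quad \text{for } j \ge 2.
\]

We show by induction on $j$ that every $g \in \Gamma$ with $\dim F(g) = j$ is nonpositive on $R_{j+1}$. In Case~2, which includes $j = 0$, this holds already on $R_1$. In Case~1, the successors of $g$ are nonpositive on $R_j$, so $g \le 0$ is an $L(g)$-cut for $R_j$. For $j = 1$ it is a split cut. For $j \ge 2$, we use that every integral lattice-free polyhedron is contained in a member of $\cM$; see \cite{NZ} and \cite[Section~1]{AKW}. An $L(g)$-cut is also an $L$-cut for every lattice-free $L \supseteq L(g)$. Hence $g \le 0$ on $R_{j+1}$.

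It follows that $Q = R_{d+1} = c_\cM^{\,d-1}(c_\cS^{k_0+2}(P))$. By monotonicity, the same holds with any $k \ge k_0+2$ in place of $k_0+2$.
\end{proof}

\section{A cutting-plane algorithm for fixed dimension}\label{sec:algorithm}

We now turn the tangent cuts of Lemma~\ref{lem:cut} into the algorithm of Theorem~\ref{thm:algorithm}. Let $d$ be fixed, and let $P$ be a nonempty polytope given by integral inequalities $s_1 \ge 0, \ldots, s_m \ge 0$. Let $\sigma$ be the encoding length of this system together with $c$. The current relaxation is denoted by $R$, and initially $R = P$.

The core of the algorithm is a procedure that receives an integer $\delta$ with $|\delta| \le 2^{\poly(\sigma)}$. It either finds $z \in P \cap \Z^d$ with $\sprod{c}{z} > \delta$, or it adds split cuts until $\sprod{c}{x} \le \delta$ holds on $R$. Put
\[
\ell_0(x) := \sprod{c}{x} - \delta, \qquad \ell_i := s_i + 1 \quad (1 \le i \le m), \qquad \nu := m+1.
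\]
Let $\Omega$ be the set on which all $\ell_i$ are positive. Its integer points are exactly the points $z$ that we are looking for. We use the barrier \ref{b:log}, so that $G = \prod_{i=0}^m \ell_i^{1/(2\nu)}$. Each $\|\cdot\|_x$ is a norm, because $P$ is bounded. We take $\theta := 2^{-d^2}/(5d)$ and $\kappa$ as in \eqref{eq:kappa}, and we fix $2 \le U \le 2^{\poly(\sigma)}$ with $\ell_i \le U$ on $P$ for all $i$.

\subsubsection*{Step 1: Choosing a vertex}

Enumerate the vertices of $R$. If none of them has $\ell_0 \ge 1$, then $\ell_0 \le 0$ is a split cut for $R$. We add it, unless it already holds on $R$, and stop.

Otherwise, among the vertices with $\ell_0 > 0$, choose a vertex $v$ that maximizes $\ell_0/G$. This is done by comparing the rational numbers $(\ell_0/G)^{2\nu}$. Let $\lambda := \ell_0(v)/G(v)$. The function $\ell_0 - \lambda G$, extended by continuity, is convex on the polytope $\setcond{x \in R}{\ell_0(x) \ge 0}$. It is nonpositive at the vertices of this polytope, each of which is a vertex of $R$ or has $\ell_0 = G = 0$. Hence
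\begin{equation}\label{eq:invariant}
\ell_0 \le \lambda G \qquad \text{on } R \cap \Omega.
\end{equation}
Since $G \le \sqrt{U}$ on $P \cap \Omega$ and some vertex has $\ell_0 \ge 1$, we have $\lambda \ge 1/\sqrt{U}$. If $\ell_0(v) \le 1$, then $G(v) \ge \sqrt{\ell_0(v)}$, and so $\sqrt{\ell_0(v)} \ge \lambda$. In any case,
\begin{equation}\label{eq:height}
\ell_0(v) \ge 1/U.
\end{equation}

\subsubsection*{Step 2: Rounding the vertex}

Compute a basis $u_1, \ldots, u_d$ of $\Z^d$ that is reduced in the sense of \cite{LLL} with respect to $\|\cdot\|_v$, and let $\pi_1, \ldots, \pi_d$ be the dual basis. The product of the lengths $\|u_i\|_v$ is at most $2^{d(d-1)/4}$ times the determinant of the lattice in this norm. By Hadamard's inequality, $\|u_i\|_v \|\pi_i\|_* \le 2^{d^2}$ for all $i$. Following Babai \cite{Bab}, let $z := \sum_i z_i u_i$, where $z_i$ is an integer nearest to $\sprod{\pi_i}{v}$.

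If $\|z - v\|_v < 1$, then $z \in \Omega$ by \ref{b:dikin}. We return $z$ and stop. Otherwise, the triangle inequality gives an index $i$ with
\[
\dist(\sprod{\pi_i}{v}, \Z) \ge \frac{1}{d\, \|u_i\|_v} \ge \theta\, \|\pi_i\|_*.
\]
Then the split with normal vector $\pi_i$ that contains $v$ satisfies \eqref{eq:insplit} for $x = v$.

\subsubsection*{Step 3: Adding the cut}

By \eqref{eq:invariant}, Lemma~\ref{lem:cut} applies to $h = \ell_0/\lambda$. It shows that $\ell_0 \le (1-\kappa)\lambda T_v$ is a split cut for $R$. Explicitly, this is the rational inequality $g \le 0$ with
\begin{equation}\label{eq:cut}
g(x) := \ell_0(x) - (1-\kappa)\, \ell_0(v) \left( \frac12 + \frac{1}{2\nu} \sum_{i=0}^m \frac{\ell_i(x)}{\ell_i(v)} \right).
\end{equation}
The coefficients of $g$, as well as the coordinates of the points of $P$, are at most $2^{\poly(\sigma)}$ in absolute value. By rounding the coefficients and lowering the constant term, we obtain an affine function $\widetilde{g}$ of encoding length $\poly(\sigma)$ with
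\begin{equation}\label{eq:rounding}
g - \frac{\kappa}{4U} \le \widetilde{g} \le g \qquad \text{on } P.
\end{equation}
This bound on the encoding length does not depend on the earlier cuts. The inequality $\widetilde{g} \le 0$ is again a split cut for $R$. We add it and go back to Step~1.

\begin{lemma}\label{lem:count}
Each cut added in Step~3 removes the vertex $v$. One run of the procedure adds $O((\nu^2 \log U)^d)$ cuts, where the implied constant depends only on $d$.
\end{lemma}

\begin{proof}
Let $\gamma := 1 + \kappa/4$. To each $x \in P$ with $\ell_0(x) \ge 1/U$ we assign its \emph{type} $(\lfloor \log_\gamma \ell_i(x) \rfloor)_{i=0}^m$. By \eqref{eq:height}, the vertex $v$ has a type. If $x$ has the same type as $v$, then all ratios $\ell_i(x)/\ell_i(v)$ lie between $1/\gamma$ and $\gamma$. Thus \eqref{eq:cut} gives
\[
g(x) \ge \ell_0(v) \big( 1/\gamma - (1-\kappa)\gamma \big) \ge \frac{\kappa}{2}\, \ell_0(v) \ge \frac{\kappa}{2U},
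\]
and $\widetilde{g}(x) > 0$ by \eqref{eq:rounding}. So the cut removes all points of the type of $v$, and no type occurs in Step~3 twice.

All values $\ell_i(x)$ under consideration lie in $[1/U,U]$. Hence the type of $x$ is determined by its position relative to $H = O(\nu \kappa^{-1} \log U) = O(\nu^2 \log U)$ hyperplanes. An arrangement of $H$ hyperplanes in $\R^d$ has $O(H^d)$ faces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
By Lemma~\ref{lem:count}, the relaxation $R$ has polynomially many inequalities throughout a run of the procedure, each of encoding length $\poly(\sigma)$. Since $d$ is fixed, Steps~1--3 take polynomial time.

It remains to perform a binary search. Choose integers $\alpha < \beta$ of encoding length $\poly(\sigma)$ with $\alpha < \sprod{c}{x} \le \beta$ on $P$. As long as $\alpha < \beta$, run the procedure with $\delta := \lfloor (\alpha+\beta)/2 \rfloor$, keeping all earlier cuts. If it returns a point $z$, set $\alpha := \sprod{c}{z}$. Otherwise, set $\beta := \delta$. At all times, $\sprod{c}{x} \le \beta$ holds on $R$, and $R$ contains $P \cap \Z^d$. After $\poly(\sigma)$ runs we have $\alpha = \beta$. If some point was returned, then the last one maximizes $\sprod{c}{x}$ over $R$. If not, then $\alpha$ has its initial value, and so $R = \emptyset$.
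\end{proof}

\begin{remark}
For fixed $d$, the integer hull of a rational polytope has polynomially many vertices \cite{HL,CHKM}, and hence a description by polynomially many inequalities of polynomial encoding length. Applying Theorem~\ref{thm:algorithm} to each of them shows that the entire integer hull can be derived by polynomially many split cuts.

Some questions are not settled by our arguments. The degree of the polynomial in Theorem~\ref{thm:algorithm} grows with $d$, and we do not know whether $\varphi(d) \poly(\sigma)$ split cuts suffice for some function $\varphi$. The vertex removed by a cut is chosen by the ratio $\ell_0/G$, so it need not be the optimum of the current linear program. Finally, we have no reason to believe that the exponent $4$ in Theorem~\ref{thm:pure} is optimal.
\end{remark}

\end{document}
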